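\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\dy}{\,\mathrm dy}
\newcommand{\dt}{\,\mathrm dt}
\allowdisplaybreaks

\title[Eulerian solutions of the semigeostrophic equations]{The integrability threshold for Eulerian solutions of the semigeostrophic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass{35J96, 35J70, 35Q86, 49Q22.}
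\keywords{semigeostrophic equations, Eulerian solutions, linearized Monge-Amp\`ere equations, weak type estimates, stability of optimal transport}

\begin{abstract}
We study the three-dimensional semigeostrophic equations in a bounded convex domain. We prove that every solution of the dual system whose density is compactly supported and belongs to $L^p$, $p>2$, is a weak solution in Eulerian variables, with velocity in $L^r_{loc}$ for all $r<2-2/p$. For every $p<2$ this is false. The proof rests on estimates for the linearized Monge-Amp\`ere equation in divergence form that require no bound on the Hessian determinant, and on a decomposition of the Coriolis term over the heights of sections. The same estimates show that Brenier potentials are Lipschitz from $W_s$ to $L^s$ for all $2\le s<\infty$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the semigeostrophic equations
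\begin{equation}\label{eq:SG}
\partial_tDP+(u\cdot D)DP=J(DP-x),\qquad \div u=0
\end{equation}
in a bounded convex domain $\Omega\subset\R^3$, with $u\cdot\nu=0$ on $\partial\Omega$. Here $P_t$ is a convex function, $u_t$ is the velocity, $\nu$ is the outer normal, and $J(x_1,x_2,x_3)=(-x_2,x_1,0)$. Let $\rho_t$ be the push-forward by $DP_t$ of the Lebesgue measure on $\Omega$, and let $\phi_t(y)=\sup_{x\in\Omega}\{x\cdot y-P_t(x)\}$. By Brenier's theorem \cite{Br}, $\rho_t$ determines $P_t$ up to a constant. Formally, $\rho$ solves the dual system
\begin{equation}\label{eq:dual}
\partial_t\rho+\div(\rho U)=0,\qquad U=J(y-D\phi),\qquad \det D^2\phi=\rho ,
\end{equation}
and $\chi=-\partial_t\phi$ solves the linearized Monge-Amp\`ere equation
\begin{equation}\label{eq:LMA}
\div(\Phi D\chi)=\div(\rho U),
\end{equation}
where $\Phi$ is the cofactor matrix of $D^2\phi$.

By an \emph{$L^p$ dual solution} we mean a weakly continuous curve $(\rho_t)_{t\ge0}$ of densities of mass $|\Omega|$ that solves \eqref{eq:dual} in distributions and that, on each bounded time interval, is bounded in $L^p$ and supported in a fixed ball. Such a solution exists for every compactly supported $\rho_0\in L^p$, $p>1$; see Benamou--Brenier \cite{BB} and Cullen--Feldman \cite{CF}. The difficulty is to return to \eqref{eq:SG}, because the candidate velocity
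\begin{equation}\label{eq:formal}
u=(\partial_tD\phi+D^2\phi\,U)\circ DP
\end{equation}
has no evident meaning. As in \cite{ACDF2}, we call $(P,u)$ a \emph{weak Eulerian solution} if $u\in L^\infty_{loc}([0,\infty);L^1_{loc}(\Omega))$, $\div u_t=0$ in $\Omega$ for a.e.\ $t$, and
\begin{equation}\label{eq:weak}
\int_0^\infty\!\!\int_\Omega \big[(\partial_t\varphi+u\cdot D\varphi)DP+\varphi J(DP-x)\big]\dx\dt+\int_\Omega\varphi_0\,DP_0\dx=0
\end{equation}
for all $\varphi\in C_c^\infty([0,\infty)\times\Omega)$.

Cullen and Feldman \cite{CF} avoided $u$ by using a Lagrangian formulation. Ambrosio, Colombo, De Philippis and Figalli constructed Eulerian solutions on the two-dimensional torus \cite{ACDF1} and in three-dimensional convex domains \cite{ACDF2}. They made sense of each term in \eqref{eq:formal} by the $W^{2,1}$ estimate of \cite{DF}. In \cite{ACDF2} this requires $\rho_0$ to be bounded, to decay at infinity, and to be locally bounded from below on all of $\R^3$, so that $DP_0$ is unbounded. Compactly supported data were left there as an open problem. Without a lower bound on the determinant, the $W^{2,1}$ estimate is false \cite{Mo}.

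The regularity theory of \eqref{eq:LMA} has been developed under similar hypotheses. Assuming $0<\lambda\le\det D^2\phi\le\Lambda$, and building on the Harnack inequality of Caffarelli--Guti\'errez \cite{CG}, H\"older estimates were proved by Loeper \cite{Lo} for nearly constant determinant and by Le \cite{Le} in the plane. L.~Wang \cite{Wa} gave a new proof in the plane, treated higher dimensions under an integrability condition, and asked whether that condition can be removed. Cui, Gu, Le, Wang and Zhou \cite{CGLWZ} recently showed that it can.

We remove both the lower and the upper bound on the density, and we find the exponent at which the passage from \eqref{eq:dual} to \eqref{eq:SG} breaks down.

\begin{thm}\label{thm:main}
Let $\Omega\subset\R^3$ be a bounded convex domain and let $2<p\le\infty$. For every $L^p$ dual solution there is a vector field $u$ such that $(P,u)$ is a weak Eulerian solution and
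$$u\in L^\infty_{loc}\big([0,\infty);L^r_{loc}(\Omega)\big)\qquad\text{for all }1\le r<2-\frac2p .$$
If $p=\infty$, this also holds for $r=2$. If $\Omega$ is smooth and uniformly convex, then $L^r_{loc}(\Omega)$ can be replaced by $L^r(\Omega)$, and $\int_\Omega u_t\cdot D\psi\dx=0$ for a.e.\ $t$ and all $\psi\in C^1(\overline\Omega)$.
\end{thm}

In particular, \eqref{eq:SG} has a global weak Eulerian solution for every Lipschitz convex $P_0$ with $\rho_0\in L^p$, $p>2$. The exponent $2$ cannot be lowered.

\begin{thm}\label{thm:sharp}
Let $\Omega$ be the unit ball and let $1<p<2$. There is a stationary $L^p$ dual solution for which no vector field $u$ makes $(P,u)$ a weak Eulerian solution.
\end{thm}

\begin{rem}
We do not decide the case $p=2$. Theorem \ref{thm:sharp} is about a given dual solution; it does not exclude other Eulerian solutions with the same initial datum. We make no claim about uniqueness or about the flow of $u$.
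\end{rem}

We never estimate the two terms of \eqref{eq:formal} separately. At each time, $u$ solves a div-curl system with coefficient matrix $D^2P$, and we prove two estimates for this system whose constants do not depend on $P$. One is an $L^2$ estimate. The other is a weak type $(1,1)$ estimate, which holds when the curl vanishes. The main new step is to bring the Coriolis term, which has nonzero curl, within reach of the second estimate. We write it, modulo gradients, as an integral over the heights $h$ of the sections of $P$. Each piece is smooth in the dual variable at height $h$, and its response is an explicit field plus a curl-free field with integrable divergence.

The two estimates also give a bound for \eqref{eq:LMA} itself. In contrast with the maximum principles in \cite{Le,Wa,CGLWZ}, it involves no bound on $\det D^2\phi$.

\begin{thm}\label{thm:LMA}
Let $\Omega\subset\R^n$ be a smooth bounded convex domain, and let $P\in C^\infty(\overline\Omega)$ satisfy $D^2P>0$ on $\overline\Omega$. Let $\phi$ be the Legendre transform of $P$ on $\Omega^*=DP(\Omega)$, and let $\rho=\det D^2\phi$. Suppose that $\chi$ and $U$ are smooth on $\overline{\Omega^*}$, that \eqref{eq:LMA} holds in $\Omega^*$ with $(\Phi D\chi-\rho U)\cdot\nu=0$ on $\partial\Omega^*$, and that $\int\chi\rho\dy=0$. Then
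$$\|\chi\|_{L^s(\rho)}\le Cs\,\diam(\Omega)\,\|U\|_{L^s(\rho)}\qquad\text{for }2\le s<\infty,$$
where $C$ is an absolute constant.
\end{thm}

\begin{cor}\label{cor:stab}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded convex domain. Let $\mu_0,\mu_1$ be compactly supported measures of mass $|\Omega|$, and let $P_i$ be the convex function with $\int_\Omega P_i\dx=0$ whose gradient pushes the Lebesgue measure on $\Omega$ to $\mu_i$. Then
$$\|P_1-P_0\|_{L^s(\Omega)}\le Cs\,\diam(\Omega)\,W_s(\mu_0,\mu_1)\qquad\text{for }2\le s<\infty,$$
where $W_s^s$ is the minimum of $\int|y_1-y_0|^s\,\mathrm d\pi$ over couplings $\pi$ of $\mu_0$ and $\mu_1$.
\end{cor}

For $s=2$, stability estimates of this kind are due to Letrouit--Manole \cite{LM}, Ruan \cite{Ru} and Han--Zhu \cite{HZ}. Our $L^2$ estimate uses the same Bochner identity as \cite{HZ}, with the curl retained. The weak type estimate adapts Cabr\'e's contact set argument for the Neumann problem \cite{Cab}. The decomposition uses the logarithmic Laplace transform, as in the entropic barrier of Bubeck--Eldan \cite{BE}, and the Macbeath regions of convex geometry \cite{ELR}.

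The paper is arranged as follows. Section \ref{sect:lin} contains the two linear estimates and the proof of Theorem \ref{thm:LMA}. In Section \ref{sect:vel} we prove the a priori bound for the velocity. Theorem \ref{thm:main}, Corollary \ref{cor:stab} and Theorem \ref{thm:sharp} are proved in Section \ref{sect:SG}.

\section{Linearized Monge-Amp\`ere equations without determinant bounds}\label{sect:lin}

In this section and the next, $\Omega\subset\R^n$ is a smooth convex domain with $\overline\Omega\subset B_\ell=B_\ell(0)$, $P\in C^\infty(\overline\Omega)$, and $H:=D^2P>0$ on $\overline\Omega$. We write $\|\cdot\|_r$ for the norm of $L^r(\Omega)$.

\subsection{The equation in physical variables}
For $f\in L^2(\Omega;\R^n)$, let $\G f\in W^{1,2}(\Omega)$ be the mean zero solution of the Neumann problem
\begin{equation}\label{eq:G}
\int_\Omega H^{-1}(f-D\G f)\cdot D\psi\dx=0\qquad\text{for all }\psi\in W^{1,2}(\Omega),
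\end{equation}
and put $\T f=H^{-1}(f-D\G f)$. Then $\T f$ is divergence free and tangent to $\partial\Omega$, and it is smooth on $\overline\Omega$ if $f$ is. The operator $\T$ vanishes on gradients and satisfies
\begin{equation}\label{eq:energy}
\int_\Omega H\T f\cdot\T f\dx\le\int_\Omega H^{-1}f\cdot f\dx .
\end{equation}
In particular it is bounded on $L^2$, with a norm that may depend on $P$. Under the change of variables $y=DP(x)$ we have $\rho\dy=\mathrm dx$, $\Phi=\rho H$ and $D_y=H^{-1}D_x$. Thus the boundary value problem of Theorem \ref{thm:LMA} says exactly that
\begin{equation}\label{eq:change}
\chi\circ DP=\G(U\circ DP).
\end{equation}

We measure the curl of a vector field $f$ by the Hilbert--Schmidt norm
$$|\mathrm df|_H:=\big|H^{-1/2}(Df-Df^T)H^{-1/2}\big| .$$
Note that $|\mathrm d(H\T f)|_H=|\mathrm df|_H$.

\subsection{Two estimates}

\begin{lem}\label{lem:L2}
Let $w$ be a smooth vector field on $\overline\Omega$.
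\begin{enumerate}
\item If $w\cdot\nu=0$ on $\partial\Omega$, then
$$\int_\Omega|w|^2\dx\le\ell^2\int_\Omega\Big(\frac14|\mathrm d(Hw)|_H^2+5(\div w)^2\Big)\dx .$$
\item Suppose that $Hw$ is a gradient and $\div w=0$. If $\eta$ is concave on $\overline\Omega$, smooth near $\partial\Omega$ and zero on $\partial\Omega$, then
$$\int_\Omega(-D^2\eta)\,w\cdot w\le\int_{\partial\Omega}|D\eta|\,(w\cdot\nu)^2 ,$$
where $D^2\eta$ is understood as a measure.
\end{enumerate}
\end{lem}

\begin{proof}
Since $D^3P$ is symmetric, $HDw$ and $D(Hw)$ have the same antisymmetric part. Hence the antisymmetric part of $H^{1/2}DwH^{-1/2}$ has norm $\frac12|\mathrm d(Hw)|_H$. This matrix is similar to $Dw$, so
\begin{equation}\label{eq:sign}
\tr\big((Dw)^2\big)\ge-\tfrac14|\mathrm d(Hw)|_H^2 .
\end{equation}
Let $Z=(w\cdot D)w-w\div w$. Then $\div Z=\tr((Dw)^2)-(\div w)^2$, and two integrations by parts give
\begin{equation}\label{eq:boch}
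\begin{aligned}
\int_\Omega\eta\div Z={}&\int_\Omega D^2\eta\,w\cdot w+2\int_\Omega(w\cdot D\eta)\div w\\
&+\int_{\partial\Omega}\big[\eta\,Z\cdot\nu-(w\cdot\nu)(w\cdot D\eta)\big].
\end{aligned}
\end{equation}

For (1), take $\eta=\ell^2-|x|^2$. Since $w$ is tangent and $\Omega$ is convex, $Z\cdot\nu=-(w\cdot D)\nu\cdot w\le0$ on $\partial\Omega$. By \eqref{eq:sign} and \eqref{eq:boch},
$$2\int_\Omega|w|^2\le\ell^2\int_\Omega\Big(\frac14|\mathrm d(Hw)|_H^2+(\div w)^2\Big)+4\ell\int_\Omega|w||\div w| ,$$
and Young's inequality gives (1). For (2), the left side of \eqref{eq:boch} is nonnegative by \eqref{eq:sign}, and $D\eta=-|D\eta|\nu$ on $\partial\Omega$.
\end{proof}

\begin{lem}\label{lem:weak}
Let $w=H^{-1}Dg$ with $g\in C^\infty(\overline\Omega)$, and set
$$m=\int_\Omega|\div w|+\int_{\partial\Omega}|w\cdot\nu| .$$
Then $|\{x\in\Omega:|w|>\lambda\}|\le16\ell m/\lambda$ for all $\lambda>0$.
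\end{lem}

\begin{proof}
Assume first that $\div w\le b$ in $\Omega$ for a constant $b\ge0$, and that $w\cdot\nu\ge0$ on $\partial\Omega$. Fix $t>0$. For $z\in\Omega$ consider
$$F_z(x)=DP(x)\cdot(x-z)-P(x)+tg(x),\qquad DF_z=H(x-z+tw).$$
Let $x$ be a minimum point of $F_z$ on $\overline\Omega$. If $x\in\partial\Omega$, then $DF_z(x)=-c\nu$ with $c\ge0$, so that
$$(x-z+tw)\cdot\nu=-c\,H^{-1}\nu\cdot\nu\le0 .$$
This is impossible because $(x-z)\cdot\nu>0$. Therefore $x\in\Omega$, $x+tw(x)=z$, and $D^2F_z(x)=H(I+tDw)\ge0$. The eigenvalues of $I+tDw(x)$ are then real and nonnegative, with sum at most $n+tb$. Hence $0\le\det(I+tDw(x))\le e^{tb}$.

Let $\Gamma$ be the set of $x\in\Omega$ at which this last inequality holds and $x+tw(x)\in\Omega$. We have shown that $x+tw$ maps $\Gamma$ onto $\Omega$, so $|\Omega|\le e^{tb}|\Gamma|$ by the area formula. Since $|w|\le2\ell/t$ on $\Gamma$,
\begin{equation}\label{eq:onesided}
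|\{|w|>2\ell/t\}|\le(1-e^{-tb})|\Omega|\le tb|\Omega| .
\end{equation}

In the general case we may assume $m>0$, since otherwise $w=0$. Choose smooth functions $\sigma\ge|\div w|$ on $\overline\Omega$ and $\tau\ge|w\cdot\nu|$ on $\partial\Omega$ with
$$b|\Omega|:=\int_\Omega\sigma+\int_{\partial\Omega}\tau\le2m .$$
Let $w_1=H^{-1}Dg_1$ solve $\div w_1=b-\sigma$ in $\Omega$ and $w_1\cdot\nu=\tau$ on $\partial\Omega$. Both $w_1$ and $w_1+w$ satisfy the assumptions of the first part. By \eqref{eq:onesided}, $|\{|w|>4\ell/t\}|\le4tm$. Take $t=4\ell/\lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:LMA}}
After a translation we may take $\ell=\diam(\Omega)$. For smooth $\sigma$ with mean $\bar\sigma$, let $\mathcal N\sigma=H^{-1}D\psi$ be the tangent field with $\div\mathcal N\sigma=\sigma-\bar\sigma$. By Lemmas \ref{lem:L2}(1) and \ref{lem:weak}, $\mathcal N$ is of strong type $(2,2)$ and of weak type $(1,1)$, with constants $C\ell$. Let $s'=s/(s-1)$. The Marcinkiewicz theorem for $s\ge3$, followed by the Riesz--Thorin theorem for $2\le s\le3$, gives $\|\mathcal N\sigma\|_{s'}\le Cs\ell\|\sigma\|_{s'}$. By \eqref{eq:G},
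$$\int_\Omega\sigma\,\G f\dx=-\int_\Omega D\G f\cdot H^{-1}D\psi\dx=-\int_\Omega f\cdot\mathcal N\sigma\dx .$$
By duality,
\begin{equation}\label{eq:Gs}
\|\G f\|_s\le Cs\ell\,\|f\|_s,\qquad2\le s<\infty .
\end{equation}
In view of \eqref{eq:change}, this proves the theorem. \qed

\section{The velocity estimate in dimension three}\label{sect:vel}

Let $n=3$. For a smooth solution of \eqref{eq:SG} we have $u=\T(J(DP-x))$. In this section we estimate this field for a fixed $P$. The density of the push-forward of $\mathrm dx$ by $DP$ is again denoted by $\rho$, so that $\rho(DP)\det H=1$.

\begin{prop}\label{prop:vel}
Assume that $|DP|\le R$ and $\|\rho\|_{L^p}\le\Lambda$, where $2<p\le\infty$. Let $q=2-2/p$, and let $1<r<q$ or $r=q=2$. Then
\begin{equation}\label{eq:TJx}
\|\T(Jx)\|_r\le C(p,r,\ell,R,\Lambda).
\end{equation}
Moreover, on $\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)\ge\delta\}$ the $L^2$ norm of $\T(JDP)$ is at most $C(\ell,\delta)$. If $\Omega$ is uniformly convex, then $\|\T(JDP)\|_2\le C(\Omega,\ell)$.
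\end{prop}

For a positive definite matrix $S$, put $[S]=(S_{11}S_{22}-S_{12}^2)^{1/2}$. This quantity is nondecreasing in $S$ and equals the operator norm of $S^{1/2}JS^{1/2}$. Define
$$a:=[H^{-1}]=\Big(\frac{H_{33}}{\det H}\Big)^{1/2},\qquad\text{so that}\quad|\mathrm d(Jx)|_H^2=8a^2 .$$
Integration along vertical lines gives $\int_\Omega H_{33}\dx\le2\pi\ell^2R$. Also $\int_\Omega(\det H)^{1-p}\dx=\int\rho^p\dy$ for $p<\infty$. By H\"older's inequality,
\begin{equation}\label{eq:aq}
\int_\Omega a^q\dx\le\Lambda\,(2\pi\ell^2R)^{1-1/p}.
\end{equation}
If $p=\infty$, then \eqref{eq:TJx} with $r=2$ already follows from \eqref{eq:aq} and Lemma \ref{lem:L2}(1). The work lies in the case $q<2$.

\subsection{Decomposition of the Coriolis term}
In this subsection and the next, $c$ and $C$ are absolute constants unless otherwise indicated. For $h>0$ and $y\in\R^3$, consider the probability measure on $\Omega$ with density proportional to
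$$x'\longmapsto\exp\Big(\frac{y\cdot x'-P(x')}h\Big).$$
Write $\E$ for the expectation, $X$ for the mean and $\Sigma$ for the covariance matrix of this measure. These are smooth functions of $(h,y)$. Set
$$A=\frac\Sigma h=D_yX,\qquad V=h\,\partial_hX,\qquad\alpha=[A],\qquad\beta=2AJV .$$
We regard functions of $y$ as functions on $\overline\Omega$ through $y=DP(x)$. For $x\in\overline\Omega$ we also write
$$\mathcal D(x')=\frac{P(x')-P(x)-DP(x)\cdot(x'-x)}h\ge0 .$$
The sublevel sets of $\mathcal D$ are the sections of $P$ at $x$.

\begin{lem}\label{lem:gibbs}
At every $x\in\overline\Omega$ and for every $h>0$,
\begin{equation}\label{eq:ellipsoid}
X+c\,\Sigma^{1/2}B_1\subset\{x'\in\Omega:\mathcal D(x')\le C\},\qquad|\Sigma^{-1/2}(x-X)|\le C,
\end{equation}
and
\begin{equation}\label{eq:beta}
|\Sigma^{-1/2}\beta|+|A^{-1/2}(D_y\beta)A^{-1/2}|+h\,|\Sigma^{-1/2}D_y\alpha|\le C\alpha .
\end{equation}
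\end{lem}

\begin{proof}
The variable $\xi=\Sigma^{-1/2}(x'-X)$ has an isotropic log-concave density $\omega$. Every such density on $\R^3$ satisfies
$$c\,\mathbf 1_{B_c}(\xi)\le\omega(\xi)\le Ce^{-c|\xi|};$$
see, for instance, \cite[Section 5]{LV}. In our case $\omega$ is largest at the point corresponding to $x'=x$, and $\mathcal D=\log(\max\omega/\omega)$. This gives \eqref{eq:ellipsoid}. It also shows that $\E|\xi|^4+\E\mathcal D^4\le C$.

Let $\widetilde{\mathcal D}=\mathcal D-\E\mathcal D$. For $\zeta\in\R^3$, let $\partial_\zeta=\zeta\cdot D_y$ and $\zeta'=\Sigma^{1/2}\zeta/h$. Differentiation under the integral sign yields
\begin{align*}
\Sigma^{-1/2}V&=\E[\widetilde{\mathcal D}\,\xi],\\
\Sigma^{-1/2}\partial_\zeta V&=\E[\widetilde{\mathcal D}\,(\xi\cdot\zeta')\,\xi]-\zeta',\\
\Sigma^{-1/2}(\partial_\zeta\Sigma)\Sigma^{-1/2}&=\E[(\xi\cdot\zeta')\,\xi\otimes\xi].
\end{align*}
The first expression is bounded by $C$ and the other two by $C|\zeta'|$. The last bound implies $|\partial_\zeta\alpha|\le C\alpha|\zeta'|$. Finally,
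$$\Sigma^{-1/2}\beta=2(A^{1/2}JA^{1/2})\,\Sigma^{-1/2}V,$$
and the matrix in parentheses has operator norm $\alpha$. Hence $|\Sigma^{-1/2}\beta|\le C\alpha$, and the product rule applied to $\beta=2\Sigma JV/h$ gives $|\Sigma^{-1/2}\partial_\zeta\beta|\le C\alpha|\zeta'|$. Since $\Sigma=hA$, these bounds are \eqref{eq:beta}.
\end{proof}

\begin{lem}\label{lem:decomp}
Let $w^h=\T(H\beta)$, with $\beta$ taken at height $h$. For $1\le r\le2$,
$$\|\T(Jx)\|_r\le\int_0^\infty\|w^h\|_r\,\frac{\mathrm dh}h .$$
\end{lem}

\begin{proof}
We have $D_xX=AH$. Put $f_h=(D_xX)^TJX$. Since $J$ is antisymmetric,
$$h\,\partial_hf_h=(D_xV)^TJX+(D_xX)^TJV=D_x(V\cdot JX)+2(D_xX)^TJV .$$
The last term equals $H\beta$. Therefore $h\,\partial_h\T f_h=w^h$.

As $h\to\infty$, $A\to0$ and so $f_h\to0$ uniformly. As $h\to0$, \eqref{eq:ellipsoid} and the uniform convexity of $P$ give $|X-x|\le C_P\sqrt h$ and $A\le C_PI$, with $C_P$ depending on $P$. Thus $X\to x$ uniformly with bounded gradient, and $f_h\rightharpoonup Jx$ in $L^2$. It follows that
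$$-\int_\varepsilon^\infty w^h\,\frac{\mathrm dh}h=\T f_\varepsilon\rightharpoonup\T(Jx)\quad\text{in }L^2\text{ as }\varepsilon\to0 .$$
The lemma follows by weak lower semicontinuity of the norm.
\end{proof}

\subsection{The size of the sections}
The quantity $\alpha$ is a version of $a$ at height $h$. The next lemma compares the two. Let
$$Q=\det(I+AH).$$
The eigenvalues of $AH$ are positive, so $Q\ge1+\tr(AH)+\sigma_2(AH)$, where $\sigma_2$ is the second elementary symmetric function of the eigenvalues.

\begin{lem}\label{lem:size}
For every $h>0$ and $1\le q\le2$,
$$\int_\Omega Q\dx\le8|\Omega|,\qquad\int_\Omega\alpha^qQ\dx\le C\int_\Omega a^q\dx .$$
\end{lem}

\begin{proof}
Consider the map $z(x)=\frac12(x+X)$ from $\Omega$ to $\Omega$. Since $X$ is a monotone function of $y$, we have $(z(x_1)-z(x_2))\cdot(DP(x_1)-DP(x_2))>0$ for $x_1\ne x_2$. So $z$ is injective. Its Jacobian is $Q/8$, which gives the first inequality.

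For $z\in\Omega$ define the symmetric convex body
$$M(z)=\{\xi:\ z\pm\xi\in\overline\Omega,\ \ P(z+\xi)+P(z-\xi)-2P(z)\le h\}.$$
Let $\widetilde P$ be $P$ minus its tangent plane at $z$. Then $0\le\widetilde P\le h$ on $z+M(z)$. If $z'\in z+\frac12M(z)$ and $\xi\in\frac12M(z)$, the second difference of $P$ at $z'$ with increment $\xi$ is therefore at most $2h$, and so $\xi/2\in M(z')$ by convexity. That is, $M(z)\subset4M(z')$. If even $z'\in z+\frac18M(z)$, then $z\in z'+\frac12M(z')$, and we can exchange the two points. We obtain
\begin{equation}\label{eq:engulf}
z'\in z+\tfrac18M(z)\quad\Longrightarrow\quad z\in z'+\tfrac12M(z')\ \text{ and }\ M(z')\subset4M(z).
\end{equation}

Now let $z=z(x)$. Since $\mathcal D(x)=0$, \eqref{eq:ellipsoid} and convexity give $0\le\mathcal D\le C$ on $z+\frac c2\Sigma^{1/2}B_1$. After decreasing $c$, we get $c\,\Sigma^{1/2}B_1\subset M(z)$. By John's lemma there is a matrix $G$ with $GB_1\subset M(z)\subset\sqrt3\,GB_1$, and then $GG^T\ge c\Sigma$.

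The convex function $\xi\mapsto\widetilde P(z+G\xi)/h$ takes values in $[0,1]$ on $B_1$. Hence the integral of its Laplacian over $B_{1/2}$ is at most $C$. By Chebyshev's inequality, $G^TH(z')G\le ChI$ for $z'$ in at least half of the set $z+\frac18M(z)$. At such points $H(z')^{-1}\ge cGG^T/h\ge cA(x)$, and so $a(z')\ge c\,\alpha(x)$. Consequently
$$\alpha(x)^q\le\frac C{|M(z)|}\int_{z+\frac18M(z)}a(z')^q\,\mathrm dz' .$$
Multiply by $Q(x)$, integrate in $x$, and change variables to $z$. By Fubini's theorem and \eqref{eq:engulf},
$$\int_\Omega\alpha^qQ\dx\le C\int_\Omega a(z')^q\,\frac{|\frac12M(z')|}{|\frac14M(z')|}\,\mathrm dz'\le C\int_\Omega a^q\dx .\qedhere$$
\end{proof}

\subsection{Proof of Proposition \ref{prop:vel}}
We have already treated $r=q=2$ in \eqref{eq:TJx}, so let $1<r<q$. From now on $C$ may depend on $p,r,\ell,R,\Lambda$.

\emph{Step 1. Splitting according to the size of $\alpha$.}
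Fix $h>0$ and $\lambda_0>0$, and let $\lambda_j=2^j\lambda_0$. Let $\kappa$ be a smooth nonincreasing function with $\kappa=1$ on $[0,1]$ and $\kappa=0$ on $[2,\infty)$. Put
$$\beta_0=\kappa(\alpha/\lambda_0)\beta,\qquad\beta_j=\big(\kappa(\alpha/\lambda_j)-\kappa(\alpha/\lambda_{j-1})\big)\beta\quad(j\ge1),$$
and $w_j=\T(H\beta_j)$. Then $w^h=\sum_jw_j$, and the sum is finite because $\alpha\le\ell^2/h$. Let $E_0=\Omega$, let $E_j=\{\alpha\ge\lambda_j/4\}$ for $j\ge1$, and let $m_j=\int_{E_j}Q\dx$. By Lemma \ref{lem:size} and \eqref{eq:aq},
\begin{equation}\label{eq:mj}
m_0\le C,\qquad m_j\le C\lambda_j^{-q}\quad(j\ge1).
\end{equation}

By \eqref{eq:beta},
\begin{equation}\label{eq:betaj}
|\Sigma^{-1/2}\beta_j|+|K_j|\le C\lambda_j\mathbf 1_{E_j},\qquad K_j:=A^{-1/2}(D_y\beta_j)A^{-1/2}.
\end{equation}
Let $S=H^{1/2}A^{1/2}$. The squares of its singular values are the eigenvalues of $AH$. Using $D_x\beta_j=(D_y\beta_j)H$ and the symmetry of $D^3P$, we find
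$$\div_x\beta_j=\tr(SK_jS^T),\qquad|\mathrm d(H\beta_j)|_H=|S(K_j-K_j^T)S^T| .$$
An antisymmetric matrix has zero diagonal in every orthonormal basis. Hence the square of the last quantity is at most $C|K_j|^2\sigma_2(AH)$. Since also $\Sigma\le\ell^2I$, we obtain
\begin{equation}\label{eq:pointwise}
\begin{gathered}
|\beta_j|+|\div_x\beta_j|\le C\lambda_jQ\mathbf 1_{E_j},\qquad|\mathrm d(H\beta_j)|_H^2\le C\lambda_j^2Q\mathbf 1_{E_j},\\
H\beta_j\cdot\beta_j\le Ch\lambda_j^2Q .
\end{gathered}
\end{equation}
Lemma \ref{lem:L2}(1) now gives
\begin{equation}\label{eq:wj2}
\|w_j\|_2^2\le C\lambda_j^2m_j\qquad(j\ge0).
\end{equation}

\emph{Step 2. The pieces with $j\ge1$.}
We first bound the flux of $\beta_j$ through the boundary. If $x\in\partial\Omega$, the ellipsoid in \eqref{eq:ellipsoid} lies on one side of the tangent plane at $x$, so $(x-X)\cdot\nu\ge c|\Sigma^{1/2}\nu|$. Let $\theta=1-\kappa(4\alpha/\lambda_j)$. This function equals $1$ on the support of $\beta_j$ and vanishes outside $E_j$. By \eqref{eq:betaj},
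$$\int_{\partial\Omega}|\beta_j\cdot\nu|\le C\lambda_j\int_{\partial\Omega}\theta\,(x-X)\cdot\nu=C\lambda_j\int_\Omega\div_x\big(\theta\,(x-X)\big)\dx .$$
We have $\div_x(x-X)=3-\tr(AH)$. By \eqref{eq:ellipsoid} and \eqref{eq:beta},
$$|(x-X)\cdot HD_y\theta|\le C\,|A^{1/2}HA^{1/2}|\,\mathbf 1_{E_j}\le CQ\mathbf 1_{E_j}.$$
Therefore $\int_{\partial\Omega}|\beta_j\cdot\nu|\le C\lambda_jm_j$.

By the definition of $\T$, the field $\beta_j-w_j$ has the form $H^{-1}Dg$, and it has the same divergence and the same boundary flux as $\beta_j$. Lemma \ref{lem:weak} and \eqref{eq:pointwise} give $|\{|w_j|>t\}|\le C\lambda_jm_j/t$. Together with \eqref{eq:wj2},
$$|\{|w_j|>t\}|\le Cm_j\min\Big\{\frac{\lambda_j}t,\frac{\lambda_j^2}{t^2}\Big\}\qquad\text{for all }t>0 .$$
Since $1<r<2$, it follows that $\|w_j\|_r^r\le C\lambda_j^rm_j\le C\lambda_j^{r-q}$. Since $r<q$, we can sum:
\begin{equation}\label{eq:high}
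\sum_{j\ge1}\|w_j\|_r\le C\lambda_0^{1-q/r}.
\end{equation}

\emph{Step 3. The piece $w_0$.}
Let $h\le1$. By \eqref{eq:wj2}, \eqref{eq:energy} and \eqref{eq:pointwise},
$$\int_\Omega|w_0|^2\dx\le C\lambda_0^2,\qquad\int_\Omega Hw_0\cdot w_0\dx\le C\lambda_0^2h .$$
The map $x+DP$ is injective and takes values in $B_{\ell+R}$, so $\int_\Omega\sigma_2(H)\le\int_\Omega\det(I+H)\le C$. Also $\int_\Omega(\det H)^{-1}\dx=\int\rho^2\dy\le C$. As $\tr H^{-1}=\sigma_2(H)/\det H$, the Cauchy--Schwarz inequality gives $\int_\Omega(\tr H^{-1})^{1/2}\dx\le C$. Hence $H\ge h^{1/2}I$ outside a set of measure at most $Ch^{1/4}$. We use the $L^2$ bound on that set and the energy bound on its complement. This gives
\begin{equation}\label{eq:low}
\|w_0\|_r\le C\lambda_0\big(h^{\frac14(\frac1r-\frac12)}+h^{\frac14}\big)\le C\lambda_0h^{2\gamma},\qquad\gamma:=\frac18\Big(\frac1r-\frac12\Big).
\end{equation}

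\emph{Step 4. Integration over the heights.}
For $h\le1$ take $\lambda_0=h^{-\gamma}$. By \eqref{eq:high} and \eqref{eq:low},
$$\|w^h\|_r\le C\big(h^\gamma+h^{\gamma(q/r-1)}\big).$$
For $h\ge1$ take $\lambda_0=\ell^2/h$. Then $w^h=w_0$, and $\|w^h\|_r\le C/h$ by \eqref{eq:wj2}. Now \eqref{eq:TJx} follows from Lemma \ref{lem:decomp}.

\emph{Step 5. The term $JDP$.}
We have $JDP=HJx-D(DP\cdot Jx)$. Therefore $v=\T(JDP)-Jx$ is divergence free, $Hv$ is a gradient, and $|v\cdot\nu|\le\ell$ on $\partial\Omega$. Apply Lemma \ref{lem:L2}(2) with
$$\eta=\min\Big\{\frac{2\ell^2}\delta\operatorname{dist}(x,\partial\Omega),\ \ell^2-|x|^2\Big\}.$$
Here $-D^2\eta=2I$ where $\operatorname{dist}(x,\partial\Omega)>\delta/2$, and the area of $\partial\Omega$ is at most $4\pi\ell^2$. This proves the interior bound. If $\Omega$ is uniformly convex, we take instead a uniformly concave $\eta$ that vanishes on $\partial\Omega$, and we get the bound on all of $\Omega$. \qed

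\section{The semigeostrophic equations}\label{sect:SG}

\subsection{Smooth approximations}\label{sect:approx}
Let $\Omega\subset\R^n$ be a bounded convex domain. Choose smooth uniformly convex domains $\Omega_k\supset\Omega$ that converge to $\Omega$ in the Hausdorff distance, with $\overline{\Omega_k}\subset B_\ell$. If $\Omega$ is smooth and uniformly convex, take $\Omega_k=\Omega$.

Suppose that $\rho^k\in C^\infty([0,T]\times\overline{B_R})$ is positive, has mass $|\Omega_k|$, and solves
$$\partial_t\rho^k+\div(\rho^kU^k)=0,$$
where $U^k$ is smooth and vanishes near $\partial B_R$. Let $P^k_t$ be the mean zero Brenier potential from $\Omega_k$ to $\rho^k_t$, and let $\phi^k_t$ be its Legendre transform. By the global regularity theorem of Caffarelli \cite{Caf} and Urbas \cite{Ur}, $P_t^k$ is smooth on $\overline{\Omega_k}$ with positive definite Hessian $H$. By the implicit function theorem it depends smoothly on $t$, and $\chi=-\partial_t\phi^k$ solves \eqref{eq:LMA} with the boundary condition of Theorem \ref{thm:LMA}; see \cite[Lemma 3.3]{ACDF2} and \cite{CDK}. Since $\partial_tP^k=-\partial_t\phi^k\circ DP^k$, \eqref{eq:change} gives
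\begin{equation}\label{eq:dtP}
\partial_tP^k=\G(U^k\circ DP^k).
\end{equation}
Here and below, $\G$ and $\T$ are the operators associated with $(\Omega_k,P^k_t)$.

Suppose that $\rho^k_t$ converges weakly to a measure $\rho_t$. The functions $P^k_t$ are $R$-Lipschitz, and the Brenier potential is unique. Hence $P^k_t$ converges uniformly on $\Omega$ to the mean zero potential $P_t$ of $\rho_t$, and $\phi^k_t\to\phi_t$ locally uniformly. By convexity,
\begin{equation}\label{eq:conv}
DP^k_t\to DP_t\ \text{ a.e.\ in }\Omega,\qquad D\phi^k_t\to D\phi_t\ \text{ a.e.\ in }\R^n,
\end{equation}
and both sequences are bounded.

\subsection{Proof of Theorem \ref{thm:main}}
Fix $T>0$. Choose $R$ so that $\rho_t$ is supported in $B_{R-2}$ for $t\le T+1$. Let $\omega_k$ be smooth probability densities on $\R\times\R^3$ supported in $(-1/k,0)\times B_{1/k}$. On $[0,T]\times\overline{B_R}$ define
$$\rho^k=c_k\Big(\rho*\omega_k+\frac1k\Big),\qquad\rho^kU^k=c_k\,(\rho U)*\omega_k,$$
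where the constant $c_k\to1$ makes the mass equal to $|\Omega_k|$. The assumptions of Section \ref{sect:approx} hold. Moreover $\|\rho^k_t\|_{L^p}\le\Lambda$ for some $\Lambda$ independent of $k$ and $t$, $|U^k|\le R+\ell$, and $\rho_t^k\rightharpoonup\rho_t$ for every $t\in[0,T]$.

Set
$$u^k=\T\big(J(DP^k-x)\big),\qquad e^k=U^k\circ DP^k-J(DP^k-x),\qquad g^k=\G e^k .$$
By \eqref{eq:dtP}, $\partial_tP^k=\G(J(DP^k-x))+g^k$. By the definition of $\T$, this gives
\begin{equation}\label{eq:approxSG}
\partial_tDP^k+(u^k\cdot D)DP^k=J(DP^k-x)+Dg^k .
\end{equation}
The field $u^k$ is divergence free and tangent to $\partial\Omega_k$.

We claim that $g^k\to0$. Indeed, $\rho^k\to\rho$ and $\rho^kU^k\to\rho U$ in $L^1((0,T)\times B_R)$. By \eqref{eq:conv},
$$\int_0^T\!\!\int_{\Omega_k}|e^k|\dx\dt=\int_0^T\!\!\int_{B_R}\big|\rho^kU^k-\rho^kJ(y-D\phi^k)\big|\dy\dt\to0 .$$
The fields $e^k$ are uniformly bounded, so they also tend to zero in $L^2$. By \eqref{eq:Gs}, $g^k\to0$ in $L^2((0,T)\times\Omega)$.

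By Proposition \ref{prop:vel}, $u^k$ is bounded in $L^\infty(0,T;L^r(\Omega'))$ for every $\Omega'\Subset\Omega$ and every $r>1$ allowed in the theorem. If $\Omega$ is smooth and uniformly convex, we may take $\Omega'=\Omega$. Along a subsequence, $u^k$ converges weakly-$*$ to a field $u$ in all these spaces. The limit is divergence free. In the uniformly convex case, the identity $\int_\Omega u^k_t\cdot D\psi\dx=0$, $\psi\in C^1(\overline\Omega)$, also passes to the limit.

Let $\varphi\in C^\infty_c([0,T)\times\Omega)$. By \eqref{eq:approxSG}, the left side of \eqref{eq:weak} for the pair $(P^k,u^k)$ equals $\int_0^T\!\int_\Omega g^kD\varphi\dx\dt$, which tends to zero. By \eqref{eq:conv} and dominated convergence, $DP^k\to DP$ in every $L^s((0,T)\times\Omega)$ with $s<\infty$, and $DP_0^k\to DP_0$ in $L^1(\Omega)$. Since $r>1$, we can pass to the limit in the product $(u^k\cdot D\varphi)DP^k$. Thus \eqref{eq:weak} holds for such $\varphi$.

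We have obtained a field $u^{(T)}$ on $(0,T)$ for each $T$. The map $t\mapsto DP_t$ is continuous in $L^1(\Omega)$, by the argument that gave \eqref{eq:conv}. Hence \eqref{eq:weak} on $[0,T)$ is equivalent to the following statement: for each $\psi\in C_c^\infty(\Omega)$, the function $\int_\Omega\psi\,DP_t\dx$ is absolutely continuous in $t$, with derivative
$$\int_\Omega\big[(u_t\cdot D\psi)DP_t+\psi J(DP_t-x)\big]\dx .$$
This statement is local in time. We therefore obtain a global solution by setting $u=u^{(T)}$ on $(T-1,T)$ for $T=1,2,\dots$. \qed

\subsection{Proof of Corollary \ref{cor:stab}}
Let $\pi$ be an optimal coupling for $W_s$, and put $y_t=(1-t)y_0+ty_1$. Take $R$ large, and let $\omega_k$ be standard mollifiers on $\R^n$. On $[0,1]\times\overline{B_R}$ define
\begin{align*}
\rho^k_t(y)&=c_k\Big(\int\omega_k(y-y_t)\,\mathrm d\pi+\frac1k\Big),\\
(\rho^kU^k)_t(y)&=c_k\int(y_1-y_0)\,\omega_k(y-y_t)\,\mathrm d\pi,
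\end{align*}
where $c_k\to1$ again normalizes the mass. The assumptions of Section \ref{sect:approx} hold, and Jensen's inequality gives $\int|U_t^k|^s\rho^k_t\dy\le c_kW_s^s$. By \eqref{eq:dtP} and Theorem \ref{thm:LMA},
$$\|P^k_1-P^k_0\|_{L^s(\Omega_k)}\le\int_0^1\|\partial_tP^k\|_{L^s(\Omega_k)}\dt\le Cs\,\diam(\Omega_k)\,c_k^{1/s}\,W_s .$$
Let $k\to\infty$. \qed

\subsection{Proof of Theorem \ref{thm:sharp}}
Since $p<2$, we can choose $m>1$ with $(3m-2)(p-1)<1$. On the unit ball define the Pogorelov-type function
$$P(x)=|x_3|^m\,(L+x_1^2+x_2^2),\qquad L=\frac{2(m+1)}{m-1}.$$
It is of class $C^1$ and is smooth for $x_3\ne0$. There the horizontal block of $D^2P$ is $2|x_3|^mI$, and
$$\det D^2P=4m(m+1)\,(2-x_1^2-x_2^2)\,|x_3|^{3m-2}>0 .$$
Hence $P$ is convex, and $DP$ is injective on $\{x_3\neq0\}$. The push-forward of the Lebesgue measure has a compactly supported density $\rho$, and
$$\int\rho^p\dy=\int_\Omega(\det D^2P)^{1-p}\dx<\infty .$$

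At $y=DP(x)$ we have $Jy=2|x_3|^mJx$, and so
$$U(y)=J(DP-x)=\Big(1-\frac1{2|x_3|^m}\Big)Jy .$$
Both $\rho$ and the scalar factor are invariant under rotations about the vertical axis, and $\rho U$ is integrable. Therefore $\div(\rho U)=0$, and $\rho$ is a stationary $L^p$ dual solution.

Suppose that $(P,u)$ is a weak Eulerian solution. On $\{x_3\ne0\}$ the function $P$ is smooth and $\div u=0$, so \eqref{eq:weak} gives $D^2P\,u=J(DP-x)$ almost everywhere. Since $D^2P\,Jx=2|x_3|^mJx$, this forces
$$u=\Big(1-\frac1{2|x_3|^m}\Big)Jx\qquad\text{a.e.}$$
As $m>1$, this field is not locally integrable in $\Omega$, a contradiction. \qed

\end{document}
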